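\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\allowdisplaybreaks[4]

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}

\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bK}{{\mathbb K}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Fr}{\operatorname{Fr}}

\title{The Noether inequality for threefolds in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\pagestyle{plain}

Every complex projective $3$-fold $X$ of general type satisfies the Noether inequality $\vol(X)\geq \frac43p_g(X)-\frac{10}3$. This was shown by M.~Chen \cite{Chen} for $p_g(X)\leq 4$, by J.~A.~Chen, M.~Chen and Jiang \cite{CCJ, CCJadd} for $p_g(X)\geq 11$, and by M.~Chen, Hu and Jiang \cite{CHJ} in the remaining range. Kobayashi's examples \cite{Kob} attain equality. With the results of Hu and Zhang \cite{HZ}, the right hand side can be rounded up to a half-integer (see \cite[Theorem 2.2]{CHPZ}). In positive characteristic, the inequality for surfaces is due to Liedtke \cite{Lie}. The case of $3$-folds was posed as \cite[Question 1.8]{CCJ} and, to our knowledge, has remained open.

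We answer this question by finding the smallest volume for each value of $p_g\geq 2$ in every positive characteristic.

\begin{thm}\label{main}
Let $X$ be a regular, geometrically integral, projective $3$-fold of general type over a field $k$ of characteristic $p>0$.
\begin{enumerate}
\item If $p_g(X)\geq 3$, then
$$
\vol(X)\geq \frac12\left\lceil\frac{8p_g(X)-20}{3}\right\rceil\geq \frac43p_g(X)-\frac{10}3 .
$$
If $p_g(X)\geq 5$ and the first inequality is an equality, then the canonical image is a surface of degree $p_g(X)-2$, and the generic fiber of the canonical map has arithmetic genus $2$.
\item If $p_g(X)=2$, then $\vol(X)\geq \frac13$.
\item Over every algebraically closed field of characteristic $p$, the first bound in (1) is attained for each $p_g\geq 3$, and the bound in (2) is attained.
\end{enumerate}
\end{thm}

Here $p_g(X)=h^0(X,K_X)$ and $\vol(X)=\vol(K_X)$, and the generic fiber of a rational map is taken on its normalized graph. For a singular $3$-fold these invariants are defined on a resolution. So the Noether inequality holds for all projective $3$-folds of general type over any algebraically closed field, including those of characteristic $2$ and $3$.

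To prove (1) and (2), we may descend $X$ and the normalized graph of its canonical map to a finitely generated field, and then pass to the separable closure. From now on, therefore, the ground field $k$ is infinite and $[k:k^p]<\infty$. Intersection numbers on a variety over a field are computed relative to that field. We use the numerical invariance and the continuity of volumes (see \cite[\S 2.2.C]{Laz}, where the proofs do not depend on the characteristic), together with the following two results.
\begin{itemize}
\item (Cossart--Piltant \cite{CP}.) A reduced quasi-projective $k$-scheme of dimension $3$ has a projective resolution which is an isomorphism over its regular locus.
\item (Castelnuovo's criterion, \cite[\S 27]{Lip}.) Let $\Gamma$ be an integral curve on a regular projective surface $S$ over a field $\bK$, and put $\kappa=H^0(\Gamma,\OO_\Gamma)$. If $(K_S\cdot\Gamma)<0$ and $\Gamma^2<0$, then $(K_S\cdot \Gamma)=\Gamma^2=-[\kappa:\bK]$, and $\Gamma$ can be contracted to give a regular projective surface. Such a curve is said to be {\it of the first kind}.
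\end{itemize}
If $K_S$ is big, every $K_S$-negative curve is of the first kind, so $S$ has a regular minimal model.

By a {\it fibration} we mean a surjective morphism $f:X\to B$, where $X$ is as in Theorem \ref{main} and $B$ is a regular projective curve with a $k$-rational point $b$. We write $F=f^*b$ and $\bK=k(B)$, and denote the generic fiber by $S$. It is a regular projective surface over $\bK$ with $K_S$ big, but it need not be smooth. Any regular projective surface $S'$ over $\bK$ with function field $k(X)$ is the generic fiber of a fibration: resolve the closure of $S'$ in some $\bP^n\times B$. If $S'$ dominates $S$, then using $\bP^n\times X$ instead we get a model dominating $X$. In particular, after a birational modification we may always assume that $K_S$ is nef.

Theorem \ref{main} rests on the following estimate for pencils.

\begin{prop}\label{pencil}
Let $f:X\to B$ be a fibration with $K_S$ nef. Assume that $K_X\equiv aF+Z$, where $a$ is a positive integer and $Z$ is an effective integral divisor. Put $h=\frac12\lceil\frac{2a}3\rceil$.
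\begin{enumerate}
\item We have $\vol(X)\geq \dfrac{a^3}{(a+1)^2}K_S^2$.
\item Suppose that $K_S^2=1$. Then $\vol(X)\geq\frac13$ if $a=1$, and
$$
\vol(X)\geq a+h-2+\frac1{(a+1)h}\qquad\text{if } a\geq 2.
$$
\end{enumerate}
\end{prop}

In characteristic $0$, the first bound comes from Kawamata's extension theorem (see \cite[Corollary 2.3]{CCJ}). Fibers with $K_S^2=1$ form the hardest case there. They are treated in \cite{CCJ, CCJadd, CHJ} by means of minimal models of $X$, vanishing theorems, and the geometry of surfaces with $K^2=1$ and $p_g=2$. Our proof uses none of these. It produces sections with the trace of Frobenius, and for (2) it lifts them from a single curve of canonical degree $1$ on $S$.

We first deduce the theorem from Proposition \ref{pencil}.

\begin{proof}[Proof of Theorem \ref{main}(1) and (2)]
Write $p_g=p_g(X)$ and $v(n)=\frac12\lceil\frac{8n-20}3\rceil$. The function $v$ is strictly increasing and $v(3)=1$. Moreover,
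\begin{equation}\label{compare}
2n-6\geq v(n)\ \text{ for } n\geq 4,\qquad 2n-6>v(n)\ \text{ for } n\geq 5.
\end{equation}
We may assume that $k$ is separably closed and that $|K_X|=|M|+Z_0$ with $|M|$ base point free. Let $\varphi:X\to\Sigma\subseteq\bP^{p_g-1}$ be the canonical morphism onto its image. Then $\Sigma$ is geometrically integral and non-degenerate, so $\deg\Sigma\geq p_g-\dim\Sigma$.

We shall use generic members of $|M|$, whose coefficients are independent variables over $k$. A non-empty intersection of such members is a localization of a vector bundle over $X$, hence regular and integral. Generic linear sections of $\Sigma$ of positive dimension are geometrically integral by Bertini's theorem \cite[Th\'eor\`eme 6.3]{Jou}.

\medskip
{\it Suppose that $\dim\Sigma=3$.} As in \cite[Theorem 2.4]{Kob}, we show that $M^3\geq 2p_g-6$. This is clear if $\deg\varphi\geq 2$. If $\varphi$ is birational, the intersection $C$ of two generic members of $|M|$ is a geometrically integral Gorenstein curve. Here $h^0(C,M|_C)\geq p_g-2$, and $K_C-M|_C\sim(2M+Z_0)|_C$ is effective. Clifford's inequality, which holds for line bundles on such a curve, gives $M^3\geq 2(p_g-3)$. Since $\vol(X)\geq M^3$ and $p_g\geq 4$, we conclude by \eqref{compare}.

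\medskip
{\it Suppose that $\dim\Sigma=1$.} Let $f:X\to B$ be given by the Stein factorization of $\varphi$. The curve $B$ is geometrically integral, so it has a rational point. Replace $X$ by a model over $B$ with $K_S$ nef. The movable part of $|K_X|$ is still the pull-back of a free linear system on $B$, of degree at least $p_g-1$. So Proposition \ref{pencil} applies with $a=p_g-1$.

If $K_S^2\geq 2$, then $\vol(X)\geq 2a^3/(a+1)^2$. This number is $\frac12$ for $a=1$, is $\frac{16}9$ for $a=2$, and always exceeds $2a-4=2p_g-6$. If $K_S^2=1$, then $\vol(X)\geq\frac13$ for $p_g=2$, and $\vol(X)>a+h-2=v(p_g)$ for $p_g\geq 3$.

\medskip
{\it Suppose that $\dim\Sigma=2$.} We need the following version of \cite[Proposition 2.9]{CCJ} over an arbitrary field. The rounding is as in \cite[Proposition 3.5]{HZ}.

\begin{claim}\label{surface}
Let $Y$ be a regular projective surface over a field $\bK$ with $K_Y$ big. Let $Y\to T$ be a surjection onto a geometrically integral regular projective curve, and $\Theta$ the pull-back of a $\bQ$-divisor of degree $1$. Assume that $K_Y\equiv 2d\Theta+G$ for a positive integer $d$ and an effective integral divisor $G$. Then
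$$
\vol(K_Y)\geq 4d+2\left\lceil\frac{2d-4}3\right\rceil,
$$
and the inequality is strict unless $(K_Y\cdot\Theta)=2$.
\end{claim}

\begin{proof}
We may contract the curves of the first kind in the fibers. Let $\Gamma$ be an integral curve dominating $T$, and $\kappa=H^0(\Gamma,\OO_\Gamma)$. As $\bK(T)\otimes_\bK\kappa$ is a field, it embeds in $\bK(\Gamma)$. Hence $[\kappa:\bK]\leq[\bK(\Gamma):\bK(T)]=(\Theta\cdot\Gamma)$. It follows that $K_Y+\Theta$ is nef, and that
\begin{equation}\label{adj}
((K_Y+\Gamma)\cdot\Gamma)=-2\chi(\OO_\Gamma)\geq-2(\Theta\cdot\Gamma).
\end{equation}
The number $(K_Y\cdot\Theta)$ is the canonical degree of the generic fiber, so it is a positive even integer. Note also that $d-1\geq\lceil\frac{2d-4}3\rceil$.

Assume that $(K_Y\cdot\Theta)\geq 4$. From $K_Y+\Theta\equiv(2d+1)\Theta+G$ we get $(K_Y+\Theta)^2\geq 4(2d+1)$. Since $(2d+1)K_Y\equiv 2d(K_Y+\Theta)+G$,
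$$
\vol(K_Y)\geq\frac{16d^2}{2d+1}>8d-4\geq 4d+2(d-1).
$$

Assume that $(K_Y\cdot\Theta)=2$. The horizontal part $G_h$ of $G$ satisfies $(G_h\cdot\Theta)=2$. So a horizontal curve $\Gamma$ has coefficient $c\leq 2$ in $G$, and
$$
(K_Y\cdot\Gamma)\geq 2d(\Theta\cdot\Gamma)+c\,\Gamma^2 .
$$
If $\Gamma$ were of the first kind, the right hand side would be non-negative, because $\Gamma^2\geq-(\Theta\cdot\Gamma)$. Thus $K_Y$ is nef and $\vol(K_Y)\geq 4d+(K_Y\cdot G_h)$. By \eqref{adj}, $(1+c)(K_Y\cdot\Gamma)\geq(2d-2c)(\Theta\cdot\Gamma)$. If $G_h$ is reduced, this gives $(K_Y\cdot G_h)\geq 2(d-1)$. Otherwise $G_h=2\Gamma$, and the integer $(K_Y\cdot\Gamma)$ is at least $\frac{2d-4}3$.
\end{proof}

Let $\{s_i\}$ be a basis of $H^0(X,M)$. Adjoin independent variables $u_i,v_i$ to $k$ to get a field $k'$. On $X_{k'}$ consider the rational function $\tau=-\sum u_is_i/\sum v_is_i$, and put $\bK=k'(\tau)$. The surface
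$$
Y=\Big\{\sum(u_i+\tau v_i)s_i=0\Big\}\subset X_{\bK}
$$
is a purely transcendental base change of the generic member of $|M|$. So it is regular and integral, and its function field is that of $X_{k'}$. It maps onto the normalization $T$ of a generic hyperplane section of $\Sigma$, and $K_Y\sim(2M+Z_0)|_Y$. Hence Claim \ref{surface} applies with $d=\deg\Sigma\geq p_g-2$.

Take a fibration $X'\to\bP^1_{k'}$ whose generic fiber is the minimal model of $Y$. Since $\tau$ is a ratio of two sections of $K_{X'}$, the system $|K_{X'}-F|$ is non-empty. Proposition \ref{pencil}(1) with $a=1$ yields
$$
\vol(X)=\vol(X')\geq\frac14\vol(K_Y)\geq v(d+2)\geq v(p_g).
$$
Equality forces $d=p_g-2$ and $(K_Y\cdot\Theta)=2$. The generic fiber of $Y\to T$ is a base change of that of $\varphi$, so the latter then has arithmetic genus $2$. In the other two cases the inequality was strict for $p_g\geq 5$.
\end{proof}

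\begin{proof}[Proof of Theorem \ref{main}(3)]
We check that the complex examples in \cite{CoP, CHPZ, CHJ} exist over every algebraically closed field $k$.

Take $\nu\in\{0,1,2\}$ and an integer $c$ with $2c\geq\nu+4$. Put $c_0=1$ and $c_1=c-1$. Consider the toric $\bP(1,1,2,5)$-bundle over $\bP^1$ with Cox coordinates of bidegrees
$$
\begin{array}{cccccc}
t_0&t_1&x_0&x_1&y&z\\ \hline
1&1&-c_0&-c_1&-\nu&-2\nu\\
0&0&1&1&2&5
\end{array}
$$
and let $V$ be a general hypersurface of bidegree $(-4\nu,10)$. The monomials $x_0^ix_1^{10-i}$, $x_i^8y$ and $x_i^5z$ occur with coefficients of positive degree in $t_0,t_1$. So the linear system embeds each chart $\{t_jx_i\neq 0\}\simeq\mathbb A^4$, and by Bertini's theorem $V$ is smooth and irreducible away from the surface $\{x_0=x_1=0\}$.

On that surface the equation is $z^2+\alpha(t_0,t_1)y^5=0$, where $\alpha$ is a general form of degree $\nu$. Where $z\neq 0$, the ambient space is smooth and the equation is linear in the coordinate $z^2/y^5$, so $V$ is smooth. At each of the $\nu$ points with $z=0$, we can eliminate the base coordinate, and find a singularity $\frac12(1,1,1)$. This is the cone over the Veronese surface, which is terminal in every characteristic.

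By adjunction $K_V$ has bidegree $(c-\nu-2,1)$. Writing $D_x$ for the divisor $\{x=0\}$ on $V$ and $F$ for a fiber, we have
$$
K_V\sim D_{x_i}+w_iF,\qquad 2K_V\sim D_y+(2c-\nu-4)F,
$$
where $w_i=c+c_i-\nu-2\geq 0$. Since $D_{x_0}\cap D_{x_1}\cap D_y=\emptyset$ and $(K_V^2\cdot F)=1$, the divisor $K_V$ is nef and
$$
K_V^3=w_0+w_1+\frac{2c-\nu-4}2=4c-6-\frac{5\nu}2=v(n),\qquad n=3c-2\nu-2 .
$$
Also $p_g(V)\geq w_0+w_1+2=n$, and equality holds by (1). Every $n\geq 3$ arises in this way.

For $p_g=2$, let $V$ be a general hypersurface of degree $16$ in $\bP(1,1,2,3,8)$, with coordinates $x_0,x_1,y,z,u$. As before, $V$ is smooth away from $\{x_0=x_1=0\}$. It is smooth along $\{x_0=x_1=0,\ yz\neq0\}$ as well, because the ambient space is smooth there and $y^8,y^5z^2,y^4u$ embed this surface. There remain two points with $z=0$, of type $\frac12(1,1,1)$, and one point with $y=u=0$. The latter has type $\frac13(1,2,2)$, since $x_0z^5$ occurs in the equation. These toric singularities are terminal in every characteristic. Thus $K_V=\OO_V(1)$, $\vol(V)=\frac13$ and $p_g(V)=2$. In all cases a resolution of $V$ is the required example.
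\end{proof}

It remains to prove Proposition \ref{pencil}. We work with positivity along the generic fiber only. Let $f:X\to B$ be a fibration and $H$ a $\bQ$-divisor on $X$. We say that $H$ is
\begin{itemize}
\item {\it horizontally free} if $|mH|$ has no base point on $S$ for some $m>0$;
\item {\it horizontally nef} if $H+A$ is horizontally free for every ample $\bQ$-divisor $A$;
\item {\it horizontally ample} if it is the sum of a horizontally nef $\bQ$-divisor and an ample one.
\end{itemize}
The last two conditions are numerical and define convex cones. The horizontally ample cone is open and is stable under adding horizontally nef divisors. Horizontally free divisors, such as $F$, are horizontally nef. Horizontal nefness is preserved by birational pull-back.

If $L$ is a divisor on $X$, a section of $L|_S$ is a rational section of $L$ with vertical poles. After multiplication by a suitable element of $\bK^*$, it becomes a section of $L+\beta F$ for $\beta\gg0$. Hence, if $H|_S$ is ample, then $H+\beta F$ is horizontally ample for $\beta\gg0$. Taking a convex combination of $H$ and $H+\beta F$, we get
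\begin{equation}\label{plusF}
\begin{gathered}
\text{if $H$ is horizontally nef and $H|_S$ is ample,}\\
\text{then $H+F$ is horizontally ample.}
\end{gathered}
\end{equation}

Let $E$ be a reduced divisor all of whose components dominate $B$. We say that $H$ {\it avoids} $E$ if, for every ample $\bQ$-divisor $A$, some effective $\bQ$-divisor $G\sim_\bQ H+A$ has no common component with $E$. This is a numerical condition, and it is preserved by adding non-negative multiples of $F$. As $k$ is infinite, a horizontally nef divisor avoids every such $E$.

\begin{prop}\label{nef}
Let $f:X\to B$ be a fibration.
\begin{enumerate}
\item If $K_S$ is nef, then $K_X+F$ is horizontally nef.
\item Let $E$ be a prime divisor such that $C=E|_S$ is a regular curve and $K_S+C$ is nef. Then $K_X+E+2F$ is horizontally nef.
\end{enumerate}
\end{prop}

For ample $K_S$, a statement with $2F$ is contained in Ejiri's version \cite[Theorem 1.6]{Eji} of the theorem of Popa and Schnell \cite{PS}. The sharp bounds require the coefficient $1$ in (1). Over $\mathbb C$, one fiber is likewise used in place of two in \cite[Proposition 2]{CCJadd}, where a multiple of an effective canonical $\bQ$-divisor is put into the boundary and compared with its log canonical threshold on the fiber. We use such a boundary too, with a multiplicity bound in place of the threshold and the trace map in place of the connectedness lemma.

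In the situation of Proposition \ref{pencil}(2), we have $(K_S\cdot Z|_S)=1$. So exactly one component $E_0$ of $Z$ has $(K_S\cdot E_0|_S)>0$. It has coefficient $1$ in $Z$, and $(K_S\cdot E_0|_S)=1$.

\begin{prop}\label{avoid}
In the situation of Proposition \ref{pencil}(2), the divisor $K_X+F-tF$ avoids $E_0$ for every rational number $t<h$.
\end{prop}

These two statements supply three sections of a multiple of a small perturbation of $K_X$, and the monomials in them suffice to bound the volume.

\begin{proof}[Proof of Proposition \ref{pencil}]
For a real number $w$, put $\mathbf w=(w_0,w_1,w_2)=(a,w,-1)$ and
$$
\Phi(w)=6\int\max\{0,\ \mathbf w\cdot\mathbf x\}\,dx_1dx_2 ,
$$
where the integral is over the triangle $x_0+x_1+x_2=1$, $x_i\geq 0$. This is the second divided difference of $\max\{0,x\}^3$ at $a,w,-1$. Thus $\Phi$ is continuous and
\begin{equation}\label{Phi}
\Phi(w)=\begin{cases}
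\dfrac{a^3}{(a-w)(a+1)}&\text{if } w\leq 0,\\[3mm]
a+w-1+\dfrac1{(a+1)(w+1)}&\text{if } w\geq 0.
\end{cases}
\end{equation}
Let $Z^+$ be the reduced sum of those components of $Z$ whose restriction to $S$ has positive $K_S$-degree.

\begin{claim}\label{three}
If $w$ is rational and $K_X-wF$ avoids $Z^+$, then $\vol(X)\geq\Phi(w)K_S^2$.
\end{claim}

\begin{proof}
Fix an ample divisor $A$, and put $L=K_X+\varepsilon A$ for a small rational $\varepsilon>0$. Then $L_S=L|_S$ is ample. We choose effective $\bQ$-divisors $G_i\sim_\bQ L-w_iF$ as follows.

Take $G_0=Z+A'$, where $A'$ is effective and $A'\equiv\varepsilon A$. Take $G_1$ with no common component with $Z^+$. Let $R$ be the coefficientwise minimum of $G_0|_S$ and $G_1|_S$. Then $R\leq Z'+A'|_S$, where $Z'$ is the part of $Z|_S$ of $K_S$-degree zero. Hence $(L_S\cdot R)=O(\varepsilon)$, and
\begin{equation}\label{degree}
(L_S\cdot(L_S-R))\geq K_S^2-O(\varepsilon)>0 .
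\end{equation}
The divisors $G_0|_S-R$ and $G_1|_S-R$ meet in a finite set. By Proposition \ref{nef}(1), $L+F$ is horizontally free. So we can take $G_2$ missing this finite set and containing no component of $G_0|_S$.

For $m$ sufficiently divisible, let $s_i\in H^0(X,m(L-w_iF))$ define $mG_i$. On $S$ the three sections span a subsystem of $|mL_S|$ with finite base locus. A general member $\Lambda$ of the pencil spanned by $m(G_0|_S-R)$ and $m(G_1|_S-R)$ misses this base locus. Let $\rho$ be a resolution of the subsystem which is an isomorphism away from its base locus, and let $M$ be the resulting free part. Since $\Lambda+mR$ belongs to the subsystem, $M-\rho^*\Lambda$ is linearly equivalent to an effective divisor. Therefore
$$
\delta:=M^2\geq(M\cdot\rho^*\Lambda)=m^2(L_S\cdot(L_S-R))>0 .
$$
So $s_1/s_0$ and $s_2/s_0$ are algebraically independent over $\bK$, and $k(X)$ has degree $\delta$ over $\bK(s_1/s_0,s_2/s_0)$.

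As $L$ is big, for some $n_0$ there are $u_1,\dots,u_\delta\in H^0(X,n_0mL)$ which are linearly independent over this subfield. Consider the products
$$
u_j\,s_0^{\alpha_0}s_1^{\alpha_1}s_2^{\alpha_2}\,f^*\xi\in H^0(X,(n+n_0)mL),
$$
where $\alpha_0+\alpha_1+\alpha_2=n$ and $\xi$ runs through a basis of $H^0(B,m(\mathbf w\cdot\alpha)b)$. They are linearly independent over $k$. By the Riemann--Roch theorem on $B$,
$$
h^0(X,(n+n_0)mL)\geq\delta m\sum_{|\alpha|=n}\max\{0,\mathbf w\cdot\alpha\}-O(n^2).
$$
Letting $n\to\infty$ gives $\vol(L)\geq\delta m^{-2}\Phi(w)$. Now let $\varepsilon\to0$ and use \eqref{degree}.
\end{proof}

By Proposition \ref{nef}(1), Claim \ref{three} applies with $w=-1$, and this proves (1). If $K_S^2=1$, then by Proposition \ref{avoid} it applies with every rational $w<h-1$. Hence $\vol(X)\geq\Phi(h-1)$. Since $h=\frac12$ for $a=1$ and $h\geq 1$ for $a\geq 2$, assertion (2) follows from \eqref{Phi}.
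\end{proof}

We are left with Propositions \ref{nef} and \ref{avoid}. Both use the following construction. Let $\Fr$ denote the absolute Frobenius morphism, and put $q=p^e$. As $[k:k^p]<\infty$, duality gives a trace map $\Fr^e_*\omega_X\to\omega_X$, which generates $\mathcal Hom(\Fr^e_*\omega_X,\omega_X)$ as an $\Fr^e_*\OO_X$-module. Let $L$ be an integral divisor, $\Delta$ an effective integral divisor, and $\Gamma$ an effective $\bQ$-divisor. Put
$$
N=L-K_X-\Delta-\Gamma,\qquad D_e=(q-1)\Delta+\lfloor q\Gamma\rfloor,
$$
$$
L_e=K_X+\Delta+\lceil qN\rceil=K_X+q(L-K_X)-D_e .
$$
Twisting the trace map by $L-K_X$ and restricting to a subsheaf, we get
$$
T_e:\Fr^e_*\OO_X(L_e)\longrightarrow\OO_X(L).
$$
This map is surjective at every point $x$ where $D_e$ has multiplicity less than $q$. Indeed, a local equation of $D_e$ then lies outside $\mathfrak m_x^{[q]}$. So it is part of a basis of the free $\OO_{X,x}$-module $\Fr^e_*\OO_{X,x}$, and some multiple of it has trace $1$.

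The next lemma is a variant of the argument in \cite[\S 3]{Eji}.

\begin{lem}\label{trace}
If $N-F$ is horizontally ample, then for $e\gg0$ the image of $T_e:H^0(S,L_e|_S)\to H^0(S,L|_S)$ lies in the $\bK$-span of $H^0(X,L)$.
\end{lem}

\begin{proof}
Choose a rational $t>1$ and an integer $m>0$ such that $mN$ and $mt$ are integral and $V=H^0(X,m(N-tF))$ has no base point on $S$. For $0\leq i<m$, put $R_i=K_X+\Delta+\lceil iN\rceil$. Since $V$ defines a morphism from $S$ to a projective space over $\bK$, the module $\bigoplus_{j\geq0}H^0(S,(R_i+jmN)|_S)$ is finitely generated over $\operatorname{Sym}(V\otimes_k\bK)$. Extending the generators, we find an integer $\beta$ such that, for all $i$ and $j$, the space $H^0(S,(R_i+jmN)|_S)$ is spanned over $\bK$ by $H^0(X,R_i+jm(N-tF)+\beta F)$.

Write $q=jm+i$ and $d_e=jmt-\beta$. We obtain a generically surjective map $\OO_B(d_eb)^{\oplus r_e}\to f_*\OO_X(L_e)$ for some $r_e$. As $t>1$, we have $d_e-q\to\infty$. So for $e\gg0$,
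$$
H^1\big(B,(\Fr^e_*\OO_B(d_eb))(-b)\big)=H^1(B,\OO_B((d_e-q)b))=0 .
$$
Thus $\Fr^e_*\OO_B(d_eb)$ is generated by global sections at $b$, hence at the generic point. Therefore $\Fr^e_*f_*\OO_X(L_e)=f_*\Fr^e_*\OO_X(L_e)$ is generically generated by global sections, and so is its image in $f_*\OO_X(L)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{nef}]
We combine Keeler's regularity argument \cite{Kee} with an induction that keeps one ample divisor fixed, as in \cite{Siu}. Let $A$ be a very ample divisor on $X$.

\begin{claim}\label{free}
Assume that $N-F$ is horizontally ample, that $(N-2A)|_S$ is ample, and that $D_e$ has multiplicity less than $q$ at every point of $S$ for all $e$. Then $|L|$ has no base point on $S$.
\end{claim}

\begin{proof}
For $i=1,2$ and $e\gg0$, Serre vanishing gives $H^i(S,(L_e-qiA)|_S)=0$. So $\Fr^e_*\OO_S(L_e)$ is $0$-regular with respect to $A|_S$, hence globally generated. Since $T_e$ is a surjection of sheaves on $S$, the image of $H^0(S,L_e|_S)$ generates $\OO_S(L)$. Now apply Lemma \ref{trace}.
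\end{proof}

For (2), put $H_m=m(K_X+E+2F)+3A$. Then $H_0$ is ample, and $(H_m-2A)|_S$ is ample for all $m\geq0$. Suppose that $H_m$ is horizontally nef, and take
$$
L=H_{m+1},\qquad\Delta=E,\qquad\Gamma=0,\qquad N=H_m+2F .
$$
By \eqref{plusF}, $N-F$ is horizontally ample. As $C$ is regular, $D_e=(q-1)E$ has multiplicity less than $q$ on $S$. By Claim \ref{free}, $H_{m+1}$ is horizontally nef. So $\frac1mH_m$ is horizontally nef for all $m>0$, and (2) follows by letting $m\to\infty$.

For (1), put $H_m=m(K_X+F)+3A$. Claim \ref{free} with $\Delta=\Gamma=0$ shows that $H_1$ is horizontally nef. Since $K_X$ is big, there is an effective $\bQ$-divisor $D\sim_\bQ K_X+F$. Fix a rational $0<\delta<1$ such that $\delta D$ has multiplicity less than $1$ at every point of $S$. Suppose that $H_m$ is horizontally nef for some $m\geq1$, and take $L=H_{m+1}$, $\Delta=0$ and $\Gamma=\delta D$. Then
$$
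N-F\sim_\bQ(m-\delta)(K_X+F)+3A=\Big(1-\frac\delta m\Big)H_m+\frac{3\delta}mA
$$
is horizontally ample, and $(N-2A)|_S\sim_\bQ(m-\delta)K_S+A|_S$ is ample. By Claim \ref{free}, $H_{m+1}$ is horizontally nef, and we conclude as before.
\end{proof}

\begin{proof}[Proof of Proposition \ref{avoid}]
Put
$$
\lambda=\sup\{t\in\bQ\mid K_X+F-tF\text{ avoids }E_0\}.
$$
This number is finite, because a divisor avoiding $E_0$ is pseudo-effective. It is non-negative by Proposition \ref{nef}(1). We have to show that $\lambda\geq h$.

Among the birational morphisms $\sigma:S'\to S$ from regular projective surfaces on which the strict transform $C$ of $E_0|_S$ is regular, choose one with the fewest exceptional curves. Let $\pi:W\to X$ be a regular projective model inducing $\sigma$ on generic fibers. Let $E$ be the strict transform of $E_0$, so that $E|_{S'}=C$. We write $F$ for $\pi^*F$ as well, and put $P=\pi^*(K_X+F)$. Then $P$ is horizontally nef, $P|_{S'}=\sigma^*K_S$ is nef and big, and $(P\cdot C)=1$.

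First suppose that $\deg K_C\geq0$. Then $K_{S'}+C$ is nef. Indeed, a curve $C'$ with $((K_{S'}+C)\cdot C')<0$ would differ from $C$ and be $K_{S'}$-negative. So it would be a $\sigma$-exceptional curve of the first kind. The number $(C\cdot C')$ would be a non-negative multiple of $[H^0(\OO_{C'}):\bK]=-(K_{S'}\cdot C')$ and smaller than it, hence zero. Contracting $C'$ would contradict the choice of $\sigma$.

By Proposition \ref{nef}(2), $K_W+E+2F$ avoids $E$. Given an ample $\bQ$-divisor $A$ on $X$, there is an ample $\bQ$-divisor $A'$ on $W$ with $A-\pi_*A'$ ample. Pushing forward, we see that $K_X+E_0+2F$ avoids $E_0$. Since $Z-E_0$ is effective and does not contain $E_0$, the divisor
$$
K_X+Z+2F\equiv2(K_X+F)-aF
$$
also avoids $E_0$. Thus $\lambda\geq\frac a2\geq h$.

Now suppose that $\deg K_C<0$. As $P|_C$ has degree $1$, we have $C\simeq\bP^1_\bK$ and $\OO_C(P)=\OO(1)$.

\begin{claim}\label{recursion}
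For every positive integer $c$, we have $(c+3)\lambda\geq a+\lceil c\lambda\rceil$.
\end{claim}

\begin{proof}
Put $j=\lceil c\lambda\rceil-2$ and
$$
L=K_W+E+(c+1)P-jF .
$$
It suffices to find a member of $|L|$ not containing $E$. For then, pushing it forward and adding $Z-E_0$, we get an effective divisor which does not contain $E_0$ and is numerically equivalent to $(c+3)(K_X+F)-(a+j+2)F$.

\medskip
{\it Step 1. We construct an effective $\bQ$-divisor $\Gamma$ on $W$, not containing $E$, such that $(\Gamma\cdot C)<c$ and $N-F$ is horizontally ample, where $N=L-K_W-E-\Gamma$.}

Write $P|_{S'}\sim_\bQ A_1+\gamma C+D_1$, where $A_1$ is ample, $\gamma\geq0$, and $D_1\geq0$ does not contain $C$. Since $(P\cdot C)>0$, the divisor $nP|_{S'}+\gamma C$ is nef for $n\gg0$. Let $D$ be the closure of $\frac1{n+1}D_1$ in $W$. Then $(P-D)|_{S'}$ is ample. In particular $(D\cdot C)<1$, and $H=P-D+\beta F$ is horizontally ample for some integer $\beta$.

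Since $j+1<c\lambda$, we can choose rational numbers $t<\lambda$ and $0<\theta<1$ with
$$
c((1-\theta)t-\theta\beta)>j+1 .
$$
Next choose an ample $\bQ$-divisor $A$ on $X$ so small that $\theta H-(1-\theta)\pi^*A$ is horizontally ample and
$$
(1-\theta)(1+(\pi^*A\cdot C))+\theta(D\cdot C)<1 .
$$
As $t<\lambda$, pulling back from $X$ gives an effective $G\sim_\bQ P-tF+\pi^*A$ not containing $E$. Put $\Gamma=c((1-\theta)G+\theta D)$. Then $(\Gamma\cdot C)<c$, and
$$
N-F\sim_\bQ P+c\big(\theta H-(1-\theta)\pi^*A\big)+\big(c((1-\theta)t-\theta\beta)-j-1\big)F
$$
is horizontally ample.

\medskip
{\it Step 2. We reduce to a computation on $C$.} This is the usual lifting of Frobenius stable sections (cf.\ \cite{Sch}).

Consider $T_e$ on $W$ with this $\Gamma$ and with $\Delta=E$. It maps $\Fr^e_*\OO_W(L_e-E)$ into $\OO_W(L-E)$, so it induces a commutative diagram
$$
\begin{array}{ccc}
H^0(S',L_e|_{S'})&\longrightarrow&H^0(C,L_e|_C)\\
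\big\downarrow{\scriptstyle T_e}&&\big\downarrow{\scriptstyle T_{e,C}}\\
H^0(S',L|_{S'})&\longrightarrow&H^0(C,L|_C).
\end{array}
$$
As $N|_{S'}$ is ample, $H^1(S',K_{S'}+\lceil qN\rceil|_{S'})=0$ for $e\gg0$. So the top arrow is surjective. If $T_{e,C}\neq0$, then some section in the image of $T_e$ is non-zero on $C$. By Lemma \ref{trace}, some element of $H^0(W,L)$ is then non-zero on $C$, as required.

\medskip
{\it Step 3. We show that $T_{e,C}\neq0$.}

Put $R=\lfloor q\Gamma\rfloor|_C$, an effective divisor of degree less than $cq$. Then
$$
\OO_C(L)=\omega_C\otimes\OO(c+1),\qquad\OO_C(L_e)=\omega_C\otimes\OO(q(c+1))(-R).
$$
The map $T_{e,C}$ is obtained by twisting and restricting the map $\Fr^e_*\omega_C\to\omega_C$ induced by $\Fr^e_*(\omega_{S'}(C))\to\omega_{S'}(C)$. The latter is surjective, since $(q-1)C$ has multiplicity less than $q$. So the former is a non-zero element of $\operatorname{Hom}(\Fr^e_*\omega_C,\omega_C)\simeq H^0(C,\OO_C)$. It is therefore the trace map of $C$, up to a non-zero scalar. By Serre duality, $T_{e,C}$ is dual to
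$$
H^1(\bP^1_\bK,\OO(-c-1))\longrightarrow H^1(\bP^1_\bK,\OO(\deg R-q(c+1))),\qquad\xi\longmapsto r\xi^q,
$$
where $r\in\bK[x,y]$ is a form defining $R$.

Take a monomial $x^uy^v$ occurring in $r$, and put $i=\lfloor u/q\rfloor+1$ and $i'=c+1-i$. Since $u+v<cq$, we have $i,i'\geq1$, $u<qi$ and $v<qi'$. Hence the image of the \v{C}ech class $x^{-i}y^{-i'}$ contains the basis element $x^{u-qi}y^{v-qi'}$ with non-zero coefficient. So $T_{e,C}\neq0$.
\end{proof}

We can now finish the proof of the proposition. Claim \ref{recursion} with $c=1$ gives $4\lambda\geq a+\lceil\lambda\rceil$, and in particular $\lambda\geq\frac a3$. If $a=3n$, this says that $\lambda\geq n=h$. If $a=3n+1$, then $\lceil\lambda\rceil\geq n+1$, so $\lambda\geq n+\frac12=h$.

Finally let $a=3n+2$, so that $h=n+1$. Assume that $\lambda=n+1-x$ with $x>0$. Then $x\leq\frac13$, and $c=\lfloor1/x\rfloor-1$ is a positive integer with $cx<1<(c+3)x$. Thus $\lceil c\lambda\rceil=c(n+1)$, and Claim \ref{recursion} reads
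$$
(c+3)(n+1-x)\geq3n+2+c(n+1).
$$
This means $(c+3)x\leq1$, a contradiction. Hence $\lambda\geq h$ in all cases.
\end{proof}

\end{document}
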